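\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Algebraic independence of Maass forms]{On the algebraic independence of Maass forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the algebraic relations among the Laplace eigenfunctions of a closed hyperbolic surface, and more generally among the Maass cusp forms of any lattice in $\PSL_2(\R)$. We prove that linearly independent Maass forms are algebraically independent. In fact, every algebraic partial differential equation that they satisfy follows from their eigenvalue equations, even if arbitrary holomorphic and antiholomorphic functions are allowed as coefficients. As a consequence, Arnold's strong transversality hypothesis holds for every eigenvalue of every closed hyperbolic surface. The analogous independence statement fails for cusp forms in dimension three. The proofs combine the continuation of a Maass form to a function of two points, which is nearly additive along geodesics, with differential algebra.
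\end{abstract}

\maketitle

\section{Algebraic relations among Maass forms}

\subsection{Lattices of $\PSL_2(\R)$ and their automorphic forms}

Let $\Gamma$ be a lattice in $G=\PSL_2(\R)$. We let $G$ act on the unit disc $\D$, with the metric $2|dz|/(1-|z|^2)$ and its distance $d$. Write $\partial=\partial/\partial z$, $\db=\partial/\partial\bar z$ and $\Delta=-(1-|z|^2)^2\,\partial\db$. By a {\em Maass form} for $\Gamma$ we mean a smooth function $\varphi:\D\to\C$ such that
\begin{itemize}
\item $\varphi(\gamma z)=\varphi(z)$ for all $\gamma\in\Gamma$,
\item $\varphi$ is bounded,
\item $\Delta\varphi=\lambda\varphi$ for some $\lambda>0$.
\end{itemize}
When $\Gamma\backslash\D$ is compact, for instance a Shimura curve, these are all the eigenfunctions orthogonal to the constants. Otherwise they are the Maass cusp forms.

On a round sphere or a flat torus, a product of eigenfunctions is a finite sum of eigenfunctions, so polynomial relations abound. They also abound among holomorphic automorphic forms, for a classical reason.

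\begin{proposition}\label{hol}
Any three holomorphic modular forms of the same weight for $\Gamma$ are algebraically dependent.
\end{proposition}

{\bf Proof.} There are $\binom{n+2}{2}$ monomials of degree $n$ in the three forms. By Riemann--Roch they lie in a space of dimension $O(n)$. $\Box$

\vspace{0.2cm}

No such count is available for Maass forms. On the other hand, their eigenvalues may be highly degenerate, and for arithmetic $\Gamma$ their translates are tied together by the Hecke relations. This raises the following problem.

\begin{question}\label{Q}
Do Maass forms satisfy any algebraic relations besides those that follow from linear ones? Do they satisfy any algebraic differential equations besides those that follow from $\Delta\varphi=\lambda\varphi$?
\end{question}

The closest earlier results known to us concern either the holomorphic case or particular relations of degree two.

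\begin{theorem}\label{known} The following statements hold.
\begin{enumerate}
\item[(i)] (Mahler \cite{Ma}) The modular function $j$ satisfies an algebraic differential equation of order three and none of lower order.

\item[(ii)] (Bryant \cite{Br}) No surface of constant negative curvature has a minimal isometric immersion into a round sphere.

\item[(iii)] (Reznikov \cite{Re}) On a closed hyperbolic surface, the square of a non-constant real eigenfunction is not a finite sum of eigenfunctions.

\item[(iv)] (Privat--Sigalotti \cite{PS}) The squares of the Dirichlet eigenfunctions of a generic smooth bounded Euclidean domain are linearly independent.
\end{enumerate}
\end{theorem}

Pila \cite{Pi} extended $(i)$ to several translates of $j$. Here the modular equations account for all the relations.

The coordinates of an immersion as in $(ii)$ would be eigenfunctions whose squares add up to a constant.

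Part $(iii)$ belongs to the study of the spectral expansion of $\varphi^2$ by analytic continuation, which is due to Sarnak \cite{Sa} and Bernstein--Reznikov \cite{BR}.

Part $(iv)$ is proved by perturbing the domain, and so it does not apply to a prescribed geometry. Linear independence of products of two eigenfunctions also underlies Arnold's transversality hypothesis \cite{Ar}. Colin de Verdi\`ere \cite{CdV} made this hypothesis precise and studied it for the round sphere and for flat tori, where it can fail.

\subsection{Main results}

We answer both parts of Question \ref{Q} in the negative, for every lattice.

\begin{theorem}\label{A}
Let $\varphi_1,\dots,\varphi_m$ be Maass forms, for possibly different lattices of $G$. If they are linearly independent over $\C$, then they are algebraically independent over $\C$.
\end{theorem}

In particular Maass forms have no modular equations: all the relations among the translates $\varphi\circ g$, $g\in G$, of a Maass form are generated by linear ones.

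For a non-empty connected open set $U\subseteq\D$, let $\mathcal F_U$ be the field generated by all the holomorphic and all the antiholomorphic functions on $U$. We view it inside the fraction field of the ring of complex-valued real-analytic functions on $U$. It contains $z$, $\bar z$, all holomorphic modular forms, their conjugates, and the derivatives of these.

\begin{theorem}\label{B}
Let $\varphi_1,\dots,\varphi_m$ be linearly independent Maass forms for a lattice $\Gamma$. Then the functions
$$\varphi_j,\qquad \partial^a\varphi_j,\qquad \db^a\varphi_j\qquad (1\le j\le m,\ a\ge1)$$
are algebraically independent over $\mathcal F_U$.
\end{theorem}

The eigenvalue equation expresses each mixed derivative of $\varphi_j$ linearly in these functions, with coefficients in $\C(z,\bar z)$. So Theorem \ref{B} describes all the algebraic partial differential equations over $\mathcal F_U$ satisfied by the $\varphi_j$.

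Theorem \ref{A} has the following consequences in spectral geometry. For a non-orientable surface one first passes to the orientation cover.

\begin{corollary}\label{ring}
Let $X$ be a closed hyperbolic surface. The non-constant members of an orthonormal eigenbasis of $L^2(X)$ generate a polynomial ring. No element of degree at least two of this ring is a finite sum of eigenfunctions.
\end{corollary}

\begin{corollary}\label{arnold}
Let $X$ be a closed hyperbolic surface. Let $\mu_1,\dots,\mu_r$ be distinct positive eigenvalues of $X$, and let $B_i$ be any symmetric bilinear form on the real eigenspace $E_i$ of $\mu_i$. Then there is a smooth real function $f$ of mean zero such that
$$\int_X f\,u\,u'=B_i(u,u')\qquad\text{for all $i$ and all $u,u'\in E_i$.}$$
\end{corollary}

Indeed, if the linear map $f\mapsto(B_1,\dots,B_r)$ were not onto, some non-zero quadratic form in a basis of $\bigoplus E_i$ would be orthogonal to all functions of mean zero. It would then be constant on $X$, against Theorem \ref{A}.

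When the metric is multiplied by $e^{\varepsilon f}$, the first-order variations of $\mu_i$ are the eigenvalues of $-\mu_iB_i$. Thus Corollary \ref{arnold} is the strong Arnold hypothesis of \cite{CdV}, for any finite set of eigenvalues at once and within a single conformal class.

\subsection{Plan of the article}

In Section \ref{two} we continue a Maass form to a function $\Phi(z,w)$ of two points. We show that $\Phi$ is additive along geodesics up to a bounded error, and that it is unbounded. Its values on an orbit of $\Gamma$ therefore form an approximate semigroup, which turns out to be Zariski dense. This gives Theorem \ref{A}.

Section \ref{der} treats derivatives. With $z$ fixed, the $z$-derivatives of $\Phi$ extend continuously to $|w|=1$, while $\Phi$ is transcendental over the antiholomorphic functions that do so. In subsection \ref{pB} we deduce Theorem \ref{B}. Subsection \ref{ex} gives a counterexample in dimension three.

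\section{Maass forms as functions of two points}\label{two}

Fix a lattice $\Gamma$ and linearly independent Maass forms $\varphi_1,\dots,\varphi_m$ for $\Gamma$, with eigenvalues $\lambda_1,\dots,\lambda_m$. Give $\Gamma\backslash G$ and $\Gamma\backslash\D$ their invariant probability measures. Forms with different eigenvalues are orthogonal. So, after an invertible linear substitution, we may assume that the $\varphi_j$ are orthonormal.

The next lemma is well known; it is the starting point of \cite{Sa} and \cite{BR}.

\begin{lemma}\label{ext}
Let $\varphi$ be a bounded function on $\D$ with $\Delta\varphi=\lambda\varphi$, $\lambda>0$. There is a unique function $\Phi$ on $\D\times\D$, holomorphic in $z$ and antiholomorphic in $w$, with $\Phi(z,z)=\varphi(z)$. It satisfies
\begin{equation}\label{pde}
(1-z\bar w)^2\,\frac{\partial^2\Phi}{\partial z\,\partial\bar w}=-\lambda\,\Phi .
\end{equation}
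For $g\in G$, the function attached to $\varphi\circ g$ is $\Phi(gz,gw)$. For every $R$, the function $\Phi$ and the hyperbolic norms of its first derivatives are bounded on $\{d(z,w)\le R\}$.
\end{lemma}

{\bf Proof.} A power series in $z$ and $\bar w$ that vanishes for $z=w$ is zero. This gives uniqueness, and also (\ref{pde}) and the statement on $\varphi\circ g$ once $\Phi$ exists.

Write $\lambda=s(1-s)$ with $\mathrm{Re}\,s\ge1/2$. By Helgason's theorem \cite[Introduction, Theorem 4.3]{He}, there is an analytic functional $T$ on the circle $|\xi|=1$ such that $\varphi(z)=T\big((1-|z|^2)^s|1-z\bar\xi|^{-2s}\big)$. Using principal branches, put
$$\Phi(z,w)=T\big((1-z\bar w)^s(1-z/\xi)^{-s}(1-\bar w\xi)^{-s}\big).$$
This function has the required properties.

The bounded solutions of $\Delta\varphi=\lambda\varphi$ form a Banach space for the supremum norm. By uniqueness, the map $\varphi\mapsto\Phi$ to the Fr\'echet space of holomorphic functions of $(z,\bar w)$ has closed graph, so it is continuous. All the $\varphi\circ g$ have the same norm. Hence the functions $\Phi(gz,gw)$ and their derivatives are bounded on compact sets uniformly in $g$, which gives the last assertion. $\Box$

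\vspace{0.2cm}

From now on $\Phi=(\Phi_1,\dots,\Phi_m):\D\times\D\to\C^m$ denotes the continuation of $(\varphi_1,\dots,\varphi_m)$. We have $\Phi(\gamma z,\gamma w)=\Phi(z,w)$ for $\gamma\in\Gamma$. Bernstein and Reznikov \cite{BR} obtained a bound that amounts to linear growth of $\Phi$ in $d(z,w)$. We need more precise information.

\begin{proposition}\label{add}
There is a constant $C$ such that
\begin{enumerate}
\item[(i)] $|\Phi(z,w)-\Phi(z',w')|\le C\,\big(d(z,z')+d(w,w')\big)$ for all $z,z',w,w'\in\D$;
\item[(ii)] $|\Phi(z,w)-\Phi(z,x)-\Phi(x,w)|\le C$ whenever $x$ lies on the geodesic segment $[z,w]$.
\end{enumerate}
\end{proposition}

{\bf Proof.} We may treat one component at a time, and we drop its index. Let $c(t)=g\cdot\tanh(t/2)$, $g\in G$, be a geodesic of unit speed, and put $u(t,r)=\Phi(c(t),c(r))$. Equation (\ref{pde}) for $\varphi\circ g$ becomes
\begin{equation}\label{wave}
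u_{tr}=-\lambda\,V(r-t)\,u,\qquad V(x)=\frac1{4\cosh^2(x/2)}.
\end{equation}
By Lemma \ref{ext}, $|u|$, $|u_t|$ and $|u_r|$ are bounded on the line $t=r$ by a constant $C_0$ independent of $c$. Moreover $M(x)=\sup_{d(z,w)\le x}|\Phi(z,w)|$ is finite. Set
$$N(x)=C_0+\lambda\int_0^xV(\sigma)M(\sigma)\,d\sigma .$$

Let $t\le r$. Integrating (\ref{wave}) from the line $t=r$ in either variable gives
$$|u_t(t,r)|\le N(r-t),\qquad |u_r(t,r)|\le N(r-t).$$
A second integration gives $M(x)\le C_0+xN(x)\le(1+x)N(x)$. By Gronwall's inequality,
$$N(x)\le C_1:=C_0\exp\Big(\lambda\int_0^\infty(1+\sigma)V(\sigma)\,d\sigma\Big)<\infty .$$

$(i)$ Every pair $(z,w)$ is of the form $(c(t),c(r))$ with $t\le r$. As $\Phi$ is holomorphic in $z$, its derivatives along all unit vectors at $z$ have the same modulus, namely $|u_t(t,r)|\le C_1$. The same applies to $w$.

$(ii)$ Write $z=c(t)$, $x=c(0)$, $w=c(r)$ with $t\le0\le r$. Integrating (\ref{wave}) over $[t,0]\times[0,r]$ yields
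$$|u(t,r)-u(t,0)-u(0,r)+u(0,0)|\le\lambda C_1\int_0^\infty\sigma(1+\sigma)V(\sigma)\,d\sigma<\infty,$$
and $|u(0,0)|\le C_0$. $\Box$

\vspace{0.2cm}

For $\gamma\in\Gamma$ put
$$v(\gamma)=\Phi(0,\gamma0)\in\C^m .$$
The mean square computed in the next proof is the one used in \cite{Sa} and \cite{BR}.

\begin{proposition}\label{unb}
No non-zero linear form on $\C^m$ is bounded on $v(\Gamma)$.
\end{proposition}

{\bf Proof.} Let $\Psi=\sum c_j\Phi_j$, and suppose that $\Psi(0,\gamma0)$ is bounded on $\Gamma$. By invariance, $\Psi$ is bounded on $\Gamma0\times\Gamma0$. Proposition \ref{add} $(i)$ then gives
$$|\Psi(z,w)|\le C'\big(1+\rho(z)+\rho(w)\big),\qquad\text{where }\rho(z)=d(z,\Gamma0).$$
The function $\rho$ is square integrable on $\Gamma\backslash\D$, because area decays exponentially along the cusps. Hence
$$I(z)=\int_{\Gamma\backslash G}|\Psi(gz,g0)|^2\,dg$$
is bounded for $z\in\D$.

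We now compute $I(z)$. Put $\tilde\varphi_j(g)=\varphi_j(g0)$. Let $E$ be the raising operator, that is, the element of the complexified Lie algebra of $G$ that induces the vector field $\partial-\bar z^2\db$ on $\D$. It acts on functions on $\Gamma\backslash G$ by right differentiation, and
$$E^n\tilde\varphi_j(g)=(\partial-\bar z^2\db)^n(\varphi_j\circ g)(0)=\partial^n(\varphi_j\circ g)(0).$$
Therefore $\Phi_j(gz,g0)=\sum_{n\ge0}E^n\tilde\varphi_j(g)\,z^n/n!$. For fixed $z$ the convergence is uniform in $g$, by Lemma \ref{ext}.

The adjoint of $E$ is $-\bar E$, and
$$-\bar EE^{n+1}\tilde\varphi_j=\big(\lambda_j+n(n+1)\big)E^n\tilde\varphi_j$$
(cf.\ \cite[Chapter 2]{Bu}). Different values of $n$ give different characters of the stabilizer of $0$. So the functions $E^n\tilde\varphi_j$ are pairwise orthogonal, and for $n\ge1$
$$\|E^n\tilde\varphi_j\|^2=\prod_{k=0}^{n-1}\big(\lambda_j+k(k+1)\big)\ge\lambda_j\,(n-1)!\,n! .$$
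It follows that
$$I(z)\ge\sum_j\lambda_j|c_j|^2\sum_{n\ge1}\frac{|z|^{2n}}n .$$
This is bounded only if all the $c_j$ vanish. $\Box$

\vspace{0.2cm}

The following lemma joins two geodesic segments by inserting an element of a fixed finite set. This device is a familiar one (cf.\ \cite{AMS}).

\begin{lemma}\label{glue}
There is a constant $K$ with the following property. For all $\alpha,\beta\in\Gamma$ there is $\gamma\in\Gamma$ such that
$$|v(\gamma)-v(\alpha)-v(\beta)|\le K$$
and the segment $[0,\gamma0]$ passes within distance $K$ of $\alpha0$.
\end{lemma}

{\bf Proof.} The group $\Gamma$ fixes no point of the closed disc $\overline\D$. So for any $x,y\in\overline\D$ some $\sigma\in\Gamma$ satisfies $\sigma y\ne x$. By compactness there are a finite set $S\subset\Gamma$ and $\varepsilon>0$ such that, for any $x,y\in\overline\D$, some $\sigma\in S$ satisfies $|\sigma y-x|\ge\varepsilon$.

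A geodesic segment that stays at distance at least $R$ from $0$ has Euclidean length $O(e^{-R})$. Hence there is $R$, independent of $\alpha$ and $\beta$, such that for some $\sigma\in S$ the segment $[\alpha^{-1}0,\sigma\beta0]$ contains a point $p$ with $d(0,p)\le R$.

Put $\gamma=\alpha\sigma\beta$. Then $\alpha p$ lies on $[0,\gamma0]$, within distance $R$ of $\alpha0$. By Proposition \ref{add},
\begin{align*}
v(\gamma)=\Phi(\alpha^{-1}0,\sigma\beta0)&=\Phi(\alpha^{-1}0,p)+\Phi(p,\sigma\beta0)+O(1)\\
&=\Phi(\alpha^{-1}0,0)+\Phi(\sigma0,\sigma\beta0)+O(1),
\end{align*}
and the last expression is $v(\alpha)+v(\beta)+O(1)$. $\Box$

\vspace{0.2cm}

Fix a non-principal ultrafilter $\mathcal U$ on the positive integers, and define
$$\mathcal C=\Big\{\lim_{\mathcal U}\frac{v(\gamma_n)}n\ :\ (\gamma_n)\text{ is a sequence in $\Gamma$ with }v(\gamma_n)=O(n)\Big\}.$$

\begin{proposition}\label{cone}
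The set $\mathcal C$ is Zariski dense in $\C^m$.
\end{proposition}

{\bf Proof.} Let $\ell$ be a linear form of norm one. By Proposition \ref{unb} there is $\beta\in\Gamma$ with $|\ell(v(\beta))|>K$. Applying Lemma \ref{glue} repeatedly, we find $\gamma_n$ with $|v(\gamma_n)-n\,v(\beta)|\le nK$. The corresponding point $c\in\mathcal C$ satisfies $|c-v(\beta)|\le K$, so $\ell(c)\ne0$. Thus $\mathcal C$ contains a basis $c_1,\dots,c_m$ of $\C^m$.

By Lemma \ref{glue} again, $\mathcal C$ is closed under addition. So it contains $n_1c_1+\dots+n_mc_m$ for all positive integers $n_i$, and these points are Zariski dense. $\Box$

\subsection{Proof of Theorem \ref{A}}

Assume first that the forms belong to one lattice $\Gamma$. Let $P(\varphi_1,\dots,\varphi_m)=0$, where $P\ne0$ has degree $e$ and leading form $P_e$. The function $P(\Phi(z,w))$ vanishes for $z=w$, hence everywhere. In particular $P(v(\gamma))=0$ for all $\gamma\in\Gamma$. Dividing $P(v(\gamma_n))$ by $n^e$ and passing to the limit, we see that $P_e$ vanishes on $\mathcal C$. This contradicts Proposition \ref{cone}.

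In general, group the forms according to the commensurability classes of their lattices. Here two subgroups of $G$ are commensurable if their intersection has finite index in both. After taking intersections we have pairwise incommensurable lattices $\Gamma_1,\dots,\Gamma_k$ and maps $f_i:\Gamma_i\backslash\D\to\C^{m_i}$ whose components are the given forms. By the first case, each $f_i$ has Zariski dense image.

Consider the orbit of the base point of $\prod\Gamma_i\backslash G$ under the diagonal copy of $G$. By Ratner's theorem \cite{Ra}, its closure is the orbit of a closed connected subgroup $L\subseteq G^k$ that contains the diagonal and meets $\prod\Gamma_i$ in a lattice of $L$.

The Lie algebra of $L$ is a module over the diagonal $\mathfrak{sl}_2(\R)$. So it equals $\mathfrak{sl}_2(\R)\otimes A$ for a subspace $A\subseteq\R^k$, and $A$ must be a unital subalgebra. Thus $A$ consists of the vectors that are constant on the blocks of a partition of $\{1,\dots,k\}$, and $L$ is the product of the diagonals of these blocks. The lattice condition forces the $\Gamma_i$ in one block to be commensurable. Hence $L=G^k$ and the orbit is dense.

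Consequently, a polynomial that vanishes at $(f_1(z),\dots,f_k(z))$ for all $z$ vanishes on the product of the images of the $f_i$. It is therefore zero. $\Box$

\section{Boundary values and derivatives}\label{der}

We return to a single lattice $\Gamma$ and keep the notation of Section \ref{two}. Put $\zeta=\bar w$ and expand
$$\Phi_j(z,w)=\sum_{a\ge0}y_{j,a}(\zeta)\,z^a .$$
The functions $y_{j,a}$ are holomorphic for $|\zeta|<1$. Let $\mathcal R$ be the ring of holomorphic functions of $\zeta\in\D$ that extend continuously to $\overline\D$.

\begin{proposition}\label{disc}
The functions $y_{1,0},\dots,y_{m,0}$ are algebraically independent over $\mathcal R$.
\end{proposition}

{\bf Proof.} Suppose that they are annihilated by a non-zero polynomial $\sum q_JX^J$ of degree $e$ with $q_J\in\mathcal R$. Let $|\xi|=1$, and let $c=\lim_{\mathcal U}v(\beta_n)/n$ be a point of $\mathcal C$.

The limit set of $\Gamma$ is the whole circle, so there are $\alpha_n\in\Gamma$ with $\alpha_n0\to\xi$. By repeating terms we may arrange that $v(\alpha_n)=o(n)$. Let $\gamma_n$ be given by Lemma \ref{glue} for the pair $(\alpha_n,\beta_n)$. Then $\lim_{\mathcal U}v(\gamma_n)/n=c$. Moreover, the radial segment $[0,\gamma_n0]$ contains a point at bounded distance from $\alpha_n0$. These points tend to $\xi$, hence so does $\gamma_n0$.

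Evaluate the relation at $w=\gamma_n0$, divide by $n^e$ and pass to the limit. We get
$$\sum_{|J|=e}q_J(\bar\xi)\,c^J=0 .$$
By Proposition \ref{cone}, $q_J(\bar\xi)=0$ whenever $|J|=e$. Since $\xi$ was arbitrary, these $q_J$ vanish by the maximum principle. This is a contradiction. $\Box$

\vspace{0.2cm}

The remaining $y_{j,a}$ are iterated integrals of the $y_{j,0}$. We treat them by differentiating relations, in the manner of the Ostrowski--Kolchin theorem \cite{Ko}.

\begin{proposition}\label{jets}
The functions $y_{j,a}$, for $1\le j\le m$ and $a\ge0$, are algebraically independent over $\C(\zeta)$.
\end{proposition}

{\bf Proof.} Divide (\ref{pde}) by $(1-z\zeta)^2$ and compare the coefficients of $z^{a-1}$. For $a\ge1$ this gives
\begin{equation}\label{rec}
y_{j,a}'=-\lambda_j\,\zeta^{a-1}y_{j,0}-\frac{\lambda_j}a\sum_{1\le b<a}(a-b)\,\zeta^{a-1-b}\,y_{j,b}.
\end{equation}
By Proposition \ref{add} $(i)$ we have $y_{j,0}=O\big(\log\frac2{1-|\zeta|}\big)$. This bound is integrable along radii. So (\ref{rec}) shows, by induction, that $y_{j,a}\in\mathcal R$ for all $a\ge1$. In view of Proposition \ref{disc}, it is enough to prove that these functions are algebraically independent over $\C(\zeta)$.

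Fix $N\ge1$. Let $\mathfrak a$ be the ideal of relations among the $y_{j,a}$ with $1\le a\le N$, in the polynomial ring over $\C(\zeta)$ in variables $x_{j,a}$. Consider the derivations
\begin{align*}
\delta&=\frac\partial{\partial\zeta}-\sum_{j,a}\frac{\lambda_j}a\sum_{1\le b<a}(a-b)\,\zeta^{a-1-b}\,x_{j,b}\,\frac\partial{\partial x_{j,a}},\\
D_{j,1}&=\sum_{a=1}^N\zeta^{a-1}\frac\partial{\partial x_{j,a}} .
\end{align*}
Let $Q\in\mathfrak a$. Differentiating $Q(y)=0$ and using (\ref{rec}), we obtain
$$(\delta Q)(y)-\sum_j\lambda_j\,(D_{j,1}Q)(y)\,y_{j,0}=0 .$$
After clearing denominators in $\zeta$, this is a relation among the $y_{j,0}$ with coefficients in $\mathcal R$. By Proposition \ref{disc} its coefficients vanish. So $\mathfrak a$ is stable under $\delta$ and the $D_{j,1}$, and hence under the iterated commutators $D_{j,k+1}=[\delta,D_{j,k}]$.

We claim that, for $1\le k\le N$,
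\begin{equation}\label{tri}
D_{j,k}=\sum_{a=k}^N\kappa_{a,k}\,\zeta^{a-k}\frac\partial{\partial x_{j,a}}
\end{equation}
with constants $\kappa_{a,k}>0$ depending on $j$. This holds for $k=1$. If it holds for $k$, then $[\delta,D_{j,k}]$ annihilates $\zeta$ and the $x_{i,a}$ with $i\ne j$. It annihilates $x_{j,a}$ for $a\le k$. For $a>k$ it sends $x_{j,a}$ to
$$\Big((a-k)\,\kappa_{a,k}+\frac{\lambda_j}a\sum_{k\le b<a}(a-b)\,\kappa_{b,k}\Big)\,\zeta^{a-k-1}.$$
The constant in parentheses is positive because $\lambda_j>0$. This proves the claim.

The system (\ref{tri}) is triangular, so $\mathfrak a$ is stable under every $\partial/\partial x_{j,a}$. If $\mathfrak a$ were non-zero, it would therefore contain a non-zero element of $\C(\zeta)$, which is absurd. $\Box$

\subsection{Proof of Theorem \ref{B}}\label{pB}

Let $k$ be the fraction field of the ring of holomorphic functions on $U$.

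{\em Step 1: the functions $\partial^a\varphi_j$, $a\ge0$, are algebraically independent over $k$.} Take a relation whose coefficients are holomorphic on $U$. By uniqueness of continuation, the same relation holds among the $\partial_z^a\Phi_j(z,w)$ on $U\times\D$.

Fix $z_0\in U$ and choose $g\in G$ with $g0=z_0$. The Taylor coefficients of $z\mapsto\Phi_j(gz,gw)$ at $0$ are obtained from the $(\partial_z^a\Phi_j)(z_0,gw)$ by an invertible triangular matrix with constant entries. Apply Proposition \ref{jets} to the forms $\varphi_j\circ g$ for the lattice $g^{-1}\Gamma g$. It shows that the functions $w\mapsto(\partial_z^a\Phi_j)(z_0,w)$ are algebraically independent over $\C$. So all the coefficients of the relation vanish at $z_0$, which was arbitrary.

{\em Step 2: lowering operators.} Put $H=1-|z|^2$, $L=H^2\db$ and $R_b=\partial+2b\bar z/H$. One checks that
$$R_1L=-\Delta,\qquad R_{b+1}L=LR_b-2b .$$
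By induction, for $b\ge1$,
$$R_b\,L^b\varphi_j=-\big(\lambda_j+b(b-1)\big)\,L^{b-1}\varphi_j ,$$
and the constant on the right is not zero. Also, $L^b$ is $H^{2b}\db^b$ plus a combination of lower powers of $\db$ with coefficients in $\C[z,\bar z]$.

Fix $B\ge1$ and put $\psi_j=L^B\varphi_j$. By the above, for every $N\ge0$ the two lists
\begin{equation}\label{lists}
\psi_j,\ \partial\psi_j,\ \dots,\ \partial^{B+N}\psi_j
\qquad\text{and}\qquad
\db^B\varphi_j,\ \dots,\ \db\varphi_j,\ \varphi_j,\ \partial\varphi_j,\ \dots,\ \partial^N\varphi_j
\end{equation}
are related by an invertible matrix over $\C(z,\bar z)$.

{\em Step 3: counting.} Suppose that the theorem fails. A relation involves only finitely many antiholomorphic functions $h_1,\dots,h_e$, among which we include $\bar z$. The field $k'=k(h_1,\dots,h_e)$ is stable under $\partial$, since $\partial h_i=0$. It has transcendence degree at most $e$ over $k$. Choose $B$ at least as large as every power of $\db$ in the relation. By (\ref{lists}), the functions $\partial^a\psi_j$ are algebraically dependent over $k'$.

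Take a minimal dependent subfamily. Each of its members is algebraic over $k'$ and the other members. So there are $i$, $n$ and $n'$ such that $\partial^n\psi_i$ is algebraic over the field generated by $k'$, the $\partial^a\psi_i$ with $a<n$, and the $\partial^a\psi_j$ with $j\ne i$, $a\le n'$.

Since the characteristic is zero, we may differentiate minimal polynomials. By induction on $t\ge0$, the function $\partial^{n+t}\psi_i$ is algebraic over the field generated by $k'$, the $\partial^a\psi_i$ with $a<n$, and the $\partial^a\psi_j$ with $j\ne i$, $a\le n'+t$. Therefore, as $N\to\infty$,
$$\mathrm{tr.deg}_{k'}\ k'\big(\partial^a\psi_j:\ 1\le j\le m,\ a\le B+N\big)\le(m-1)N+O(1).$$
By (\ref{lists}), this field contains all the $\partial^a\varphi_j$ with $a\le N$. By Step 1, its transcendence degree over $k'$ is thus at least $m(N+1)-e$. For large $N$ the two bounds are incompatible. $\Box$

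\subsection{An example in dimension three}\label{ex}

Theorem \ref{A} does not extend to all hyperbolic manifolds of finite volume.

\vspace{0.2cm}

{\bf Example.} Let $f$ be a Schwartz--Bruhat function on the finite ad\`eles of $\Q(i)$. On the upper half-space $\{(z,t):z\in\C,\ t>0\}$, consider Kubota's theta series
$$\vartheta_f(z,t)=t^{1/2}\sum_{\nu\in\Q(i)}f(\nu)\,\exp\big(2\pi i\,\mathrm{Re}(\nu^2z)-2\pi|\nu|^2t\big).$$
It is $t^{1/2}$ times a Euclidean harmonic function, so it is an eigenfunction of the hyperbolic Laplacian with eigenvalue $3/4$. It is invariant under a subgroup of finite index in $\SL_2(\Z[i])$. It is a cusp form if $f=\bigotimes f_v$ is odd at two places and even at the others (see \cite{Ku}, \cite{GPS}). The map $f\mapsto\vartheta_f$ is injective on even functions, so we obtain an infinite-dimensional space of cusp forms.

Write $z=x+iy$. Then $\vartheta_f(z,t)=t^{1/2}F_f(Z)$, where
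$$Z=\begin{pmatrix}x+it&-y\\-y&-x+it\end{pmatrix},\qquad F_f(Z)=\sum_{n\in\Q^2}f(n_1+in_2)\,e^{2\pi i\,n^{T}Zn}.$$
The series $F_f$ is a holomorphic Siegel modular form of degree two and weight $1/2$.

Choose five functions $f$ for which the $\vartheta_f$ are linearly independent cusp forms. The number of monomials of degree $4n$ in the corresponding $F_f$ grows like $n^4$. These monomials are Siegel modular forms of weight $2n$ for a fixed congruence subgroup, so they lie in a space of dimension $O(n^3)$. The $F_f$ thus satisfy a non-trivial homogeneous relation, and so do the $\vartheta_f$.

Hence some hyperbolic $3$-manifold of finite volume carries five cusp forms that are linearly independent but algebraically dependent. We do not know whether this can happen on a closed hyperbolic manifold of dimension at least three.

\end{document}
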